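\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1.00in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setitemize{noitemsep,topsep=3pt,parsep=3pt}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\local}{$\mathsf{LOCAL}$\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\begin{document}

\title{Sublogarithmic Deterministic Distributed Matching\\ via Hereditary Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}
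\maketitle

\begin{abstract}
We determine the deterministic distributed complexity of maximal matching, up to a constant factor, for all maximum degrees $\Delta\le 2^{(\log n)^{1/2-\eps}}$. The main tool is \emph{hereditary rounding}, a deterministic way to fix the random choices of the nodes so that they behave well in every induced subgraph at once. Our results in the \local model are the following.
\begin{itemize}
\item A deterministic maximal matching algorithm with round complexity $O(\log^{2+\eps}\Delta+\log n/\log\log n)$, for any constant $\eps>0$. Here $\Delta$ may be replaced by the arboricity. In the range above, the complexity of the problem is therefore $\Theta(\min\{\Delta+\log^* n,\ \log n/\log\log n\})$. The $\Omega(\log n/\log\log n)$ lower bound of Balliu et al.\ [FOCS'19] was previously known to be attained only up to arboricity $\log^{1-\Omega(1)}n$, so the range grows almost exponentially. Beyond that arboricity, already for $\Delta=\log^2 n$, no sublogarithmic deterministic algorithm was known.

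\item A randomized maximal matching algorithm with round complexity $O(\log^{2+\eps}\Delta+\log\log n/\log\log\log n)$, whose dependence on $n$ is optimal.

\item For \emph{all} graphs, a deterministic $O(\log^{2/3}n)$-round algorithm that rounds a constant-approximate fractional matching to a constant-approximate integral one. It yields a deterministic $(2+\eps)$-approximation of maximum matching in $O(\log n/\log^2\log n)$ rounds. This improves on the $O(\log n)$-round constant approximation of Bourreau and Brandt [2026], and equals the randomized bound of Davies-Peck [2026].
\end{itemize}
\end{abstract}

\section{Introduction and Related Work}

Our setting is the \local model \cite{Lin92}. The input is an $n$-node graph $G=(V,E)$, which is also the communication network. Nodes carry distinct identifiers from $[N]=\{1,\dots,N\}$, where $N=n^{O(1)}$, and exchange messages with their neighbors in synchronous rounds. Message size and local computation are unrestricted. The nodes know $n$, $N$, and an upper bound $\Delta\geq2$ on the degrees. In statements about arboricity, they know an upper bound $a\ge2$ on it instead of $\Delta$.

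\subsection{Broader Context, and Hereditary Rounding}

Maximal matching was the first of the classic symmetry breaking problems to receive a polylogarithmic deterministic algorithm \cite{HKP99}. Fischer \cite{Fis17} explained this success through deterministic \emph{rounding}, and obtained a round complexity of $O(\log^2\Delta\cdot\log n)$. Ghaffari and Grunau combined rounding with clustering to reach $\widetilde O(\log^{5/3}n)$ and then $\widetilde O(\log^{8/5}n)$ rounds \cite{GG24,GG26}. Very recently, Brandt, Latypov, and Schneider \cite{BLS26} achieved $O(\log n\cdot\log^2\log n)$ rounds.

On the other side, Balliu et al.\ \cite{BBH21} proved that deterministic algorithms need $\Omega(\min\{\Delta,\allowbreak \log n/\log\log n\})$ rounds. For small degrees, this is met by the $O(\Delta+\log^*n)$-round algorithm of Panconesi and Rizzi \cite{PR01}. The term $\log n/\log\log n$ is met by an algorithm of Barenboim and Elkin \cite{BE10,BE13} when the arboricity is $\log^{1-\Omega(1)}n$. Both algorithms spend a round for each unit of (out-)degree, so both stop being sublogarithmic at degree $\log n$. This left open whether the complexity keeps growing after the degree passes $\log n/\log\log n$. We show that it does not grow at all, over an almost exponentially longer range of degrees.

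The factor $\log n$ in \cite{Fis17} arises because each rounding step makes constant progress only on average over the graph. We instead round once, in advance, and ask for a guarantee that holds in \emph{every induced subgraph}. It then holds in particular for whichever nodes are still unmatched later on. Guarantees of this kind were introduced to the problem in \cite{BLS26}, at the price of $\Theta(\log n)$ proposals per node. Our main technical contribution is a rounding method in which $\log n$ is replaced by $\log\Delta+\log\log n$. This saving is what makes a sublogarithmic running time possible.

\subsection{Our Results}

\subsubsection{Maximal Matching}

\begin{theorem}\label{thm:main}
For any constant $\eps>0$, a maximal matching can be computed deterministically in $O\big(\log^{2+\eps}a+\frac{\log n}{\log\log n}\big)$ rounds in graphs of arboricity at most $a$. In particular, $O\big(\log^{2+\eps}\Delta+\frac{\log n}{\log\log n}\big)$ rounds suffice.
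\end{theorem}

\begin{corollary}\label{cor:tight}
Let $\eps>0$ be a constant and $2\le\Delta\le2^{(\log n)^{1/2-\eps}}$. The deterministic round complexity of maximal matching in graphs of maximum degree at most $\Delta$ is
\[
\Theta\Big(\min\Big\{\Delta+\log^*n,\ \frac{\log n}{\log\log n}\Big\}\Big).
\]
\end{corollary}

\noindent Both follow from a trade-off with a free parameter $K$.

\begin{theorem}\label{thm:tradeoff}
For any integer $2\le K\le n$, a maximal matching can be computed deterministically in $O\big(\log_Kn+K^2\cdot\log\Delta\cdot\log(\Delta\log n)\big)$ rounds.
\end{theorem}

\noindent We add three comments.
\begin{itemize}
\item For $K=2$ the bound is $O(\log^2\Delta+\log n)$. The product in the bound of \cite{Fis17} thus becomes a sum.
\item A graph of girth $(\log n)^{1/2+\eps}$ has arboricity $2^{O((\log n)^{1/2-\eps})}$, by the Moore bound. Hence Theorem~\ref{thm:main} gives $O(\log n/\log\log n)$ rounds on all such graphs, whatever their maximum degree.
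\item We do not settle maximal matching for every degree. Once the arboricity is well above $2^{\sqrt{\log n}}$, the bound of \cite{BLS26} is better than ours. Whether $O(\log n/\log\log n)$ rounds suffice there remains open.
\end{itemize}

\paragraph{Randomized Maximal Matching} Through shattering \cite{BEPS16}, the result carries over to randomized algorithms.

\begin{corollary}\label{cor:rand}
For any constant $\eps>0$, a maximal matching can be computed with high probability in $O\big(\log^{2+\eps}\Delta+\frac{\log\log n}{\log\log\log n}\big)$ rounds. For $2\le\Delta\le2^{(\log\log n)^{1/2-\eps}}$, the randomized round complexity is $\Theta\big(\min\big\{\Delta+\log^*n,\frac{\log\log n}{\log\log\log n}\big\}\big)$.
\end{corollary}

For comparison, \cite{BLS26} gives $O(\log\Delta+\log\log n\cdot\log^2\log\log n)$ rounds.

\subsubsection{Approximate Maximum Matching}

For approximation, we need no restriction on the degrees.

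\begin{theorem}\label{thm:round}
Let $c\ge1$ be a constant. Given a $c$-approximate fractional matching in any graph, an $O(1)$-approximate integral matching can be computed deterministically in $O(\log^{2/3}n)$ rounds.
\end{theorem}

\begin{corollary}\label{cor:approx}
Suppose that a $T(n)$-round randomized algorithm computes a matching whose expected size is within a constant factor of the maximum. Then for any $0<\eps\le1/2$, a $(2+\eps)$-approximate maximum matching can be computed deterministically in $O\big((T(n)+\log^{2/3}n)\cdot\log\frac1\eps\big)$ rounds. In particular, $O\big(\frac{\log n}{\log^2\log n}\cdot\log\frac1\eps\big)$ rounds suffice.
\end{corollary}

The previous deterministic bounds for constant approximation were $\widetilde O(\log^{4/3}n)$ \cite{GG23}, $\widetilde O(\log^{1.2}n)$ \cite{GG26}, and $O(\log n)$ \cite{BB26}. Bourreau and Brandt \cite{BB26} discuss whether the last of these might be optimal. Corollary~\ref{cor:approx} shows that it is not. It also shows that randomness cannot help for this problem, unless the randomized complexity is below $\log^{2/3}n$.

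\subsection{Related Work, and the Origin of Our Tools}

The work closest to ours is \cite{BLS26}. We take two ideas from it: fixing random choices in advance for all induced subgraphs, and the \emph{universal tables} that let overlapping neighborhoods agree on such choices. Lemma~\ref{lem:tables} is their table argument, applied to different bad events. The step from tables to short lists and linear penalties (Lemmas~\ref{lem:packing} and~\ref{lem:uniform}) is new, as is the concurrent processing of ranks in Section~\ref{sec:epochs}. Theorem~\ref{thm:round} relies less on these new steps. There, the gain comes mainly from using a large growth parameter $K$.

That a maximal matching of a random edge sample leaves few edges behind is the idea of \emph{filtering} \cite{LMSV11}. Averaging the solutions of overlapping neighborhoods was used for linear programs in \cite{KMW06}, and exponentially decaying weights are familiar from \cite{MPX13}. We also use the peeling procedure of \cite{BE10}, the distributed Hall theorem of \cite{BMN25}, and a degree-capping step in the spirit of \cite{Sol18}.

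For randomized algorithms, constant approximation needs $\Omega(\sqrt{\log n/\log\log n})$ rounds \cite{KMW16}, and maximal matching needs $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ rounds \cite{KS25}. Davies-Peck \cite{Dav26} gave the $O(\log n/\log^2\log n)$-round approximation that we derandomize.

\section{Our Hereditary Rounding Method, in a Nutshell}

Think of $K$ as a small power of $\log n$. Then $\log_Kn=O(\log n/\log\log n)$, so we can afford to look at that distance, but only a constant number of times.

\paragraph{Ranks} Give each edge a random rank between $0$ and about $\log\Delta$, with each rank roughly twice as likely as the one below it. A dense set of nodes is then very unlikely to contain many edges of rank $j$ and none of smaller rank. What we want is a ranking such that, in every induced subgraph $G[S]$, at most $D|S|$ edges have the smallest rank present. Here $D$ should be well below $\log n$.

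\paragraph{Matching from Ranks} Given such ranks, the unmatched edges of smallest rank always form a sparse graph. We can peel this graph and match it, and then move on to the next rank. Peeling takes $\log_Kn$ rounds, which is too much to pay once per rank. We therefore let each node work on the smallest rank it currently sees. A potential function shows that the peeling time is then paid only once, and that each rank adds $O(KD)$ rounds.

\paragraph{Finding the Ranks} Each node needs a \emph{tape}, that is, an outcome of its random choices. The tables of \cite{BLS26} provide tapes that avoid all local events of probability at most $N^{-C}$ per participating node, for a constant $C$. This forces $D\geq\log n$, which is too slow. So we use the tables for a weaker purpose: each node obtains a \emph{list} of $O(\Delta\log n)$ tapes. Some ways of choosing from the lists are bad. But it is extremely unlikely that many bad choices use disjoint entries, and the tables can exclude that.

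It remains to choose from the lists. Each neighborhood could do so for itself, but different neighborhoods would disagree. Instead, each neighborhood puts a \emph{penalty} on every list entry. The penalties are small on average at every node, and their sum bounds the damage done by any choice. This condition is linear, so the penalties from different neighborhoods can be averaged. Each node then takes its cheapest entry, without further coordination.

\section{Preliminaries}

We identify nodes with their identifiers and assume $N\ge n\ge2$. We write $\Gamma(v)$ for the set of neighbors of $v$, and $\Gamma[v]=\Gamma(v)\cup\{v\}$. Logarithms are binary, except for $\ln$.

\paragraph{Matchings} The size of a maximum matching is $\nu(G)$. A fractional matching assigns values $x_e\ge0$ to the edges so that every node has \emph{load} $\sum_{e\ni v}x_e\le1$. It is $c$-approximate if $\sum_ex_e\ge\nu(G)/c$. The endpoints of a maximum matching cover all edges, so every fractional matching has value at most $2\nu(G)$.

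\paragraph{Peeling} If a node set $W$ spans at most $D|W|$ edges, then at most $|W|/K$ of its nodes have more than $2KD$ neighbors in $W$. In a graph of arboricity at most $a$, this applies to every $W$, with $D=a$.

\medskip
We use three known algorithms.

\begin{lemma}[\cite{PR01,BE10}]\label{lem:forest}
Given an acyclic orientation with out-degrees at most $A$, a maximal matching can be computed deterministically in $O(A+\log^*n)$ rounds.
\end{lemma}
\begin{proof}
The $i$-th out-edges of all nodes form a rooted forest. Color the $A$ forests with three colors each, in parallel, in $O(\log^*n)$ rounds \cite{GPS88}. Then go through the $3A$ pairs of a forest and a color. Each unmatched node of that color proposes to its parent, and each unmatched parent accepts one proposal.
\end{proof}

\begin{lemma}[\cite{Fis17}]\label{lem:fischer}
An $O(1)$-approximate maximum matching can be computed deterministically in $O(\log^2\Delta+\log^*n)$ rounds.
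\end{lemma}

\begin{lemma}[\cite{BMN25}]\label{lem:hall}
Consider a bipartite graph with known sides, in which all left degrees are at least $\delta$ and all right degrees are at most $\rho<\delta$. A matching that covers all left nodes can be computed deterministically in $O(1+\log_{\delta/\rho}n)$ rounds.
\end{lemma}

\section{Hereditary Rounding}\label{sec:rounding}

Let $\Omega$ be a finite probability space, whose elements we call \emph{tapes}. Each node $v$ holds an input string $y_v$ of at most $N^3$ bits.

\begin{definition}[Cost function]
A \emph{cost function} assigns a number $X(y,T,\omega)\ge0$ to each input string $y$, set $T\subseteq[N]$ with $|T|\le\Delta$, and tape $\omega$, in such a way that
\begin{equation}\label{eq:mgf}
\E_{\omega}\big[e^{X(y,T,\omega)}\big]\le2\qquad\text{for all $y$ and $T$.}
\end{equation}
For a node $v$ and a node set $S$, we abbreviate $X_v(S,\omega)=X(y_v,S\cap\Gamma(v),\omega)$.
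\end{definition}

\begin{lemma}[\textbf{Hereditary Rounding Lemma}]\label{lem:hereditary}
Let $X$ be a cost function known to all nodes, and let $2\le K\le n$. There is a deterministic $O(\log_Kn)$-round algorithm in which each node $v$ chooses a tape $\omega_v$ such that
\[
\sum_{v\in S}X_v(S,\omega_v)\le d\,|S|\qquad\text{for every }S\subseteq V.
\]
Here $d=\Theta(K\log(\Delta\log n))$ is a number that depends only on $K$, $\Delta$, and $N$.
\end{lemma}

\paragraph{Roadmap} In Step~1, each node obtains a list of $q$ tapes. In Step~2, each neighborhood turns these lists into penalties. In Step~3, the penalties are averaged and each node picks one tape. The parameters are
\[
L=N^6,\qquad\lambda=1+\ln(3NL),\qquad q=\lceil8\Delta\lambda\rceil,\qquad\beta=\ln(8q\Delta^2),\qquad d=24K\beta+1,
\]
\[
\kappa=\sqrt K,\qquad R=\lceil\log_\kappa N\rceil=O(\log_Kn).
\]

An \emph{instance} is a connected graph $H$ with $V(H)\subseteq[N]$ and maximum degree at most $\Delta$, together with an input string for each node. There are fewer than $2^{N^5}$ instances. For $c\in V$, let $H_c$ be the instance induced in $G$ by the nodes within distance $R+1$ of $c$. For $v\in B\subseteq V(H_c)$, the value $X_v(B,\omega)$ is the same in $H_c$ as in $G$.

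\subsection{Step 1, Short Lists}

A \emph{list} for node $v$ is a sequence $(\omega_{v,1},\dots,\omega_{v,q})$ of tapes. We call a pair $(v,i)$ with $i\in[q]$ a \emph{position}.

\begin{definition}[Blocks and packings]
A \emph{block} of an instance $H$ is a triple $(A,B,\sigma)$, where $\emptyset\ne A\subseteq B\subseteq V(H)$, the graph $H[B]$ is connected, and $\sigma\colon A\to[q]$. The block \emph{uses} the positions $(v,\sigma(v))$ for $v\in A$. Its \emph{size} is $|B|$, and its \emph{cost} is $\sum_{v\in A}X_v(B,\omega_{v,\sigma(v)})$.

For $U\subseteq V(H)$, a \emph{$U$-packing} is a set $\cF$ of blocks, each with $A\subseteq U$, no two of which use the same position. Its size and cost are the sums over its blocks.
\end{definition}

The sets $B$ in a packing may overlap, and they need not lie in $U$. The cost of a $U$-packing depends only on the lists of the nodes in $U$. We call these lists \emph{bad for $(H,U)$} if some $U$-packing $\cF$ has
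\[
\cost(\cF)>\beta\cdot\size(\cF)+\lambda|U|.
\]
Lists for all nodes of $H$ are \emph{good for $H$} if they are not bad for $(H,U)$ for any nonempty $U$.

\begin{lemma}\label{lem:packing}
Fix an instance $H$ and a nonempty $U\subseteq V(H)$. If all tapes in the lists are drawn independently from $\Omega$, then the lists are bad for $(H,U)$ with probability at most $(3NL)^{-|U|}$.
\end{lemma}
\begin{proof}
Give the block $b=(A,B,\sigma)$ the weight $w(b)=2^{|A|}e^{-\beta|B|}$. A node lies in at most $\Delta^{2s}$ connected sets of size $s$, since each such set is traced by a walk around a spanning tree. For each set $B$ of size $s$, there are at most $(q+1)^s\le(2q)^s$ choices of $(A,\sigma)$. Hence the blocks with $A\subseteq U$ have total weight at most
\[
|U|\sum_{s\ge1}\big(4q\Delta^2e^{-\beta}\big)^s=|U|\sum_{s\geq1}2^{-s}=|U|.
\]
In a fixed packing, all positions are distinct, so the terms of its cost are independent. By~\eqref{eq:mgf}, summing over all $U$-packings,
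\[
\E\Big[\sum_{\cF}e^{\cost(\cF)-\beta\size(\cF)}\Big]\le\sum_{\cF}\prod_{b\in\cF}w(b)\le\prod_{b\colon A\subseteq U}(1+w(b))\le e^{|U|}.
\]
Markov's inequality bounds the probability in question by $e^{-(\lambda-1)|U|}=(3NL)^{-|U|}$.
\end{proof}

This probability is small enough for the table argument of \cite{BLS26}, which we reproduce.

\begin{lemma}\label{lem:tables}
In $O(R)$ rounds, the nodes can deterministically choose lists that are good for $H_c$, simultaneously for all $c\in V$.
\end{lemma}
\begin{proof}
A \emph{table} has $L$ cells for each identifier in $[N]$, and each cell holds a list. Fill all cells with independent random tapes. Fix an instance $H$. A \emph{selection} consists of a nonempty set $U\subseteq V(H)$ and one cell for each $v\in U$. It is \emph{bad} if the lists in these cells are bad for $(H,U)$. By Lemma~\ref{lem:packing}, the expected number of bad selections is at most
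\[
\sum_{U\ne\emptyset}L^{|U|}(3NL)^{-|U|}\le\Big(1+\frac1{3N}\Big)^N-1<\frac12.
\]
Selections that share no cell are independent. So the probability that there are $t=N^5$ pairwise cell-disjoint bad selections is less than $2^{-t}$. There are fewer than $2^t$ instances. Hence there is a table for which no instance has $t$ such selections. All nodes use the first table with this property, in some fixed order. This needs no communication.

Each node $c$ now learns $H_c$ and picks a maximal family of pairwise cell-disjoint bad selections for $H_c$. It \emph{forbids} all cells used by this family, and informs their owners. By maximality, every bad selection for $H_c$ contains a forbidden cell. Each $c$ forbids fewer than $t$ cells of any one node, so each node has fewer than $Nt=L$ forbidden cells in total. Every node takes the list in its first cell that is not forbidden.
\end{proof}

\subsection{Step 2, Penalties}

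In this step, we fix an instance $H$ and lists that are good for $H$. No communication is involved. We first find penalties that are small on average over a given set $U$. We then make them small at every single node.

\begin{lemma}\label{lem:average}
For every nonempty $U\subseteq V(H)$, there is a function $\pi\colon U\times[q]\to\mathbb R_{\ge0}$ with $\sum_{v,i}\pi(v,i)\le2\lambda|U|$ such that every block $(A,B,\sigma)$ with $A\subseteq U$ has cost at most $2\beta|B|+\sum_{v\in A}\pi(v,\sigma(v))$.
\end{lemma}
\begin{proof}
Let $\cF$ be a $U$-packing that maximizes $\cost(\cF)-2\beta\size(\cF)$. Define $\pi(v,i)$ as the term that position $(v,i)$ contributes to $\cost(\cF)$, or as $0$ if $\cF$ does not use it. Comparing $\cF$ with the empty packing gives $\beta\size(\cF)\le\cost(\cF)/2$. Since the lists are good, $\cost(\cF)\le\cost(\cF)/2+\lambda|U|$. Thus $\sum_{v,i}\pi(v,i)=\cost(\cF)\le2\lambda|U|$.

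Now let $b=(A,B,\sigma)$ be a block with $A\subseteq U$. Remove the positions used by $b$ from the blocks of $\cF$. That is, shrink the first set of each affected block, keep its second set, and drop the block if its first set becomes empty. Then add $b$. The result is a $U$-packing. Its cost has changed by $\cost(b)-\sum_{v\in A}\pi(v,\sigma(v))$, and its size has grown by at most $|B|$. The claim follows from the choice of $\cF$.
\end{proof}

\begin{lemma}[\textbf{Penalty Lemma}]\label{lem:uniform}
There is a function $\pi\colon V(H)\times[q]\to\mathbb R_{\ge0}$ with the following two properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item For every node $v$, we have $\bar\pi(v):=\frac1q\sum_{i=1}^q\pi(v,i)\le1$.
\item For all $A\subseteq B\subseteq V(H)$ and all $\sigma\colon A\to[q]$,
\[
\sum_{v\in A}X_v(B,\omega_{v,\sigma(v)})\le6\beta|B|+\sum_{v\in A}\pi(v,\sigma(v)).
\]
\end{enumerate}
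\end{lemma}
\begin{proof}
The nonnegative functions that satisfy (ii) form a nonempty polyhedron $\Pi$. By linear programming duality,
\[
\min_{\pi\in\Pi}\ \max_v\ \bar\pi(v)=\max_z\ \min_{\pi\in\Pi}\ \sum_vz(v)\bar\pi(v),
\]
where $z$ ranges over the probability distributions on $V(H)$. So we fix $z$ and construct a $\pi\in\Pi$ with $\sum_vz(v)\bar\pi(v)\le1$.

We first smooth $z$. Let
\[
\tilde z(v)=\sum_{u\in V(H)}z(u)\,(2\Delta)^{-\dist_H(u,v)}.
\]
Then $\tilde z\ge z$, and $\tilde z>0$ because $H$ is connected. At most $\Delta^r$ nodes have distance $r$ from a given node, so $\sum_v\tilde z(v)\le2$. Moreover, the values of $\tilde z$ at adjacent nodes differ by a factor of at most $2\Delta$. Partition $V(H)$ into the sets
\[
U_k=\{v\colon(2\Delta)^k\le\tilde z(v)<(2\Delta)^{k+1}\},\qquad k\in\mathbb Z.
\]
All neighbors of a node in $U_k$ lie in $U_{k-1}\cup U_k\cup U_{k+1}$. On each nonempty $U_k$, define $\pi$ by Lemma~\ref{lem:average}. Then
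\[
\sum_vz(v)\bar\pi(v)\le\sum_k(2\Delta)^{k+1}\frac{2\lambda|U_k|}q\le\frac{4\Delta\lambda}q\sum_v\tilde z(v)\le\frac{8\Delta\lambda}q\le1.
\]

It remains to verify (ii). Given $A$, $B$, and $\sigma$, let $B_k=B\cap(U_{k-1}\cup U_k\cup U_{k+1})$. If $v\in A\cap U_k$, then all neighbors of $v$ in $B$ lie in the component $C$ of $H[B_k]$ that contains $v$. Hence $X_v(B,\cdot)=X_v(C,\cdot)$. For each $k$, and each component $C$ of $H[B_k]$ that meets $A\cap U_k$, apply Lemma~\ref{lem:average} to the block with sets $A\cap U_k\cap C$ and $C$ and the restriction of $\sigma$. Each node of $A$ is counted exactly once in these inequalities, and $\sum_k|B_k|\le3|B|$. Their sum gives (ii).
\end{proof}

\subsection{Step 3, Averaging and Choosing}

We combine the neighborhoods with weights that change slowly along edges.

\begin{lemma}\label{lem:weights}
In $O(R)$ rounds, each node $v$ can compute a probability distribution $\mu_v$ on the nodes within distance $R$ of $v$, such that $\mu_u^+(c):=\max_{v\in\Gamma[u]}\mu_v(c)$ satisfies $\sum_c\mu^+_u(c)\le4K$ for every node $u$.
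\end{lemma}
\begin{proof}
Let $w_v(c)=\kappa^{-\dist(v,c)}$ if $\dist(v,c)\le R$, and $w_v(c)=0$ otherwise. Let $Z_v=\sum_cw_v(c)\ge1$ and $\mu_v(c)=w_v(c)/Z_v$. For $v\in\Gamma[u]$, we have
\[
w_v(c)\le\kappa\,w_u(c)+1/N.
\]
The second term covers the case $\dist(v,c)=R$ and $\dist(u,c)=R+1$, as $\kappa^{-R}\le1/N$. Summing over $c$, with the roles of $u$ and $v$ exchanged, gives $Z_u\le\kappa Z_v+1\le(\kappa+1)Z_v$. Therefore
\[
\sum_c\mu_u^+(c)\le\frac{\kappa+1}{Z_u}\sum_{c\in V}\Big(\kappa\,w_u(c)+\frac1N\Big)\le(\kappa+1)^2\le4K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hereditary}]
The nodes choose lists by Lemma~\ref{lem:tables}. Each node $c$ collects the lists in $H_c$, computes penalties $\pi_c$ for $H_c$ by Lemma~\ref{lem:uniform}, and sends them to the nodes of $H_c$. Each node $v$ then chooses an index $\sigma(v)\in[q]$ that minimizes $\sum_c\mu_v(c)\pi_c(v,\sigma(v))$, and outputs $\omega_v=\omega_{v,\sigma(v)}$. All of this takes $O(R)$ rounds. A minimum is at most an average, so property (i) gives
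\begin{equation}\label{eq:cheap}
\sum_c\mu_v(c)\,\pi_c(v,\sigma(v))\le1.
\end{equation}

Fix any $S\subseteq V$. For a node $c$ and a real number $t>0$, let
\[
A=\{v\in S\colon\mu_v(c)>t\}\qquad\text{and}\qquad B=\{u\in S\colon\mu_u^+(c)>t\}.
\]
Then $A\subseteq B\subseteq V(H_c)$. For $v\in A$, every neighbor of $v$ in $S$ lies in $B$, so $X_v(S,\cdot)=X_v(B,\cdot)$. Property (ii) now reads
\[
\sum_{v\in A}X_v(S,\omega_v)\le6\beta|B|+\sum_{v\in A}\pi_c(v,\sigma(v)).
\]
Integrate this over $t>0$ and sum over $c$. Using $\sum_c\mu_v(c)=1$, Lemma~\ref{lem:weights}, and~\eqref{eq:cheap}, we get
\[
\sum_{v\in S}X_v(S,\omega_v)\le6\beta\sum_{u\in S}\sum_c\mu_u^+(c)+\sum_{v\in S}\sum_c\mu_v(c)\pi_c(v,\sigma(v))\le(24K\beta+1)|S|.\qedhere
\]
\end{proof}

\section{Maximal Matching}

We compute the ranks in Section~\ref{sec:ranks}, and use them in Section~\ref{sec:epochs} to prove Theorem~\ref{thm:tradeoff}. Section~\ref{sec:wrapup} passes from degree to arboricity. Throughout, $J=\lceil\log\Delta\rceil$.

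\subsection{Ranking the Edges}\label{sec:ranks}

\begin{definition}[Sparse ranking]
A map $r\colon E\to\{0,\dots,J\}$ is a \emph{$D$-sparse ranking} if, for every $S\subseteq V$ that spans an edge, at most $D|S|$ edges of $G[S]$ have the smallest rank occurring in $G[S]$.
\end{definition}

\begin{lemma}\label{lem:ranking}
For $2\le K\le n$, a $D$-sparse ranking with $D=\Theta(K\log(\Delta\log n))$ can be computed deterministically in $O(\log_Kn)$ rounds.
\end{lemma}
\begin{proof}
A tape is a function $\omega\colon[N]\to\{0,\dots,J\}$ whose values are independent, with $\Pr[\omega(u)\le j]=2^{j-J}$. The input of a node is its identifier. For $|T|\le\Delta$, let $m(v,T,\omega)$ be the number of elements of $T'=\{u\in T\colon u>v\}$ at which $\omega$ attains its minimum over $T'$. This number is $0$ if $T'$ is empty.

Let $t\ge1$ be an integer. For $j\ge1$, condition on the set of elements of $T'$ that have value at most $j$. Each of them has value exactly $j$ with probability $1/2$, independently. So the probability that the minimum is $j$ and is attained at least $t$ times is at most $2^{-t}$. For $j=0$, this probability is at most $\binom\Delta t2^{-Jt}\le1/t!\le2\cdot2^{-t}$. Altogether, $\Pr[m\ge t]\le(J+2)2^{-t}$. With $b=\log(J+2)$, it follows that $\Pr[m-b>s]\le2^{-s}$ for all real $s\ge0$. Hence $X=\frac13\max\{0,m-b\}$ is a cost function:
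\[
\E\big[e^X\big]\le1+\int_0^\infty\tfrac13e^{s/3}\,2^{-s}\,ds=1+\frac{1/3}{\ln2-1/3}<2.
\]

Choose tapes by Lemma~\ref{lem:hereditary}, and give each edge $\{v,u\}$ with $v<u$ the rank $\omega_v(u)$. If this edge has the smallest rank in $G[S]$, then $u$ is counted in $m(v,S\cap\Gamma(v),\omega_v)$. The number of such edges is thus at most
\[
\sum_{v\in S}\big(3X_v(S,\omega_v)+b\big)\le(3d+b)|S|.
\]
We take $D=\lceil3d+b\rceil$.
\end{proof}

\subsection{From Ranks to a Maximal Matching}\label{sec:epochs}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Compute a $D$-sparse ranking $r$ by Lemma~\ref{lem:ranking}, and set $\tau=2KD$. From the value of $d$, we have $\tau\ge\max\{2,\log(\Delta+1)\}$ and $\tau=\Omega(\log\log n)$. We start with the empty matching and work in \emph{epochs}. An edge is \emph{alive} if both its endpoints are unmatched, and a node is alive if it has an alive edge.

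\paragraph{One Epoch}
\begin{enumerate}[itemsep=1pt]
\item Each alive node $v$ computes the smallest rank $\ell(v)$ among its alive edges. Let $F$ be the graph on the alive nodes whose edges are those $\{u,v\}\in E$ with $r(\{u,v\})=\ell(u)=\ell(v)$.
\item Peel $F$ for $\tau$ rounds. In each round, every node with at most $\tau$ unpeeled $F$-neighbors is peeled.
\item Let $F'$ consist of the edges of $F$ that have a peeled endpoint. Compute a maximal matching of $F'$, and add it to the matching.
\end{enumerate}
For the last step, orient each edge of $F'$ away from the endpoint that was peeled first, breaking ties by identifier. This orientation is acyclic and has out-degrees at most $\tau$. By Lemma~\ref{lem:forest}, an epoch takes $O(\tau+\log^*n)=O(\tau)$ rounds.

\paragraph{Progress in One Epoch} Let $S_j$ be the set of alive nodes with $\ell(v)=j$ at the start of the epoch. The graph $F$ has no edges between different sets $S_j$. A set $W\subseteq S_j$ spans no edge of rank below $j$ in $G$, and the $F$-edges inside it have rank $j$. As the ranking is $D$-sparse, $W$ spans at most $D|W|$ edges of $F$. So each round of peeling shrinks the unpeeled part of $S_j$ by a factor of at least $K$. At the end, at most $K^{-\tau}|S_j|$ nodes of $S_j$ are unpeeled.

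Let $n_j$ be the number of nodes that have an alive edge of rank at most $j$ at the start of the epoch, with $n_{-1}=0$. Let $n_j'$ be the same number at its end. We claim that
\begin{equation}\label{eq:rec}
n_j'\le(\Delta+1)\,n_{j-1}+K^{-\tau}n_j.
\end{equation}
Indeed, let $\{u,v\}$ be an edge of rank at most $j$ that is alive at the end. Then $\ell(u),\ell(v)\le j$. If one of these two values is less than $j$, then $v$ is equal or adjacent to a node counted in $n_{j-1}$. Otherwise the edge has rank $j$ and belongs to $F$. It is not in $F'$, because we found a maximal matching of $F'$. So $v$ is an unpeeled node of $S_j$. This proves~\eqref{eq:rec}.

\paragraph{The Number of Epochs} Let $Q=(\Delta+1)K^\tau\le K^{2\tau}$, and consider the potential
\[
\Phi=\sum_{j=0}^Jn_j\,Q^{-j}.
\]
Initially $\Phi\le2n$. By~\eqref{eq:rec}, each epoch multiplies $\Phi$ by at most $(\Delta+1)/Q+K^{-\tau}=2K^{-\tau}\le K^{-\tau/2}$. As long as some edge is alive, $\Phi\ge Q^{-J}\ge K^{-2\tau J}$. Therefore the matching is maximal as soon as the number of epochs exceeds
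\[
\frac{2\log_K(2n)}\tau+4J.
\]
Including the ranking, the total number of rounds is $O(\log_Kn+J\tau)$, which is the claimed bound.
\end{proof}

\subsection{Wrap-Up: Arboricity and the Tight Bound}\label{sec:wrapup}

In a graph of small arboricity, all nodes of large degree can be matched beforehand.

\begin{lemma}\label{lem:hubs}
Let $G$ have arboricity at most $a$, and let $2\le K\le n$ be an integer. In $O(\log_Kn)$ rounds, one can deterministically compute a matching that covers every node of degree at least $3K^2a$.
\end{lemma}
\begin{proof}
Let $A=2Ka$. Repeatedly peel all nodes that have at most $A$ unpeeled neighbors. This splits $V$ into $O(\log_Kn)$ layers, and each node has at most $A$ neighbors in its own or later layers. Call a node a \emph{hub} if its degree is at least $3K^2a\ge(K+1)A$. A hub has at least $KA$ neighbors in earlier layers.

Form a bipartite graph with the hubs on the left and a copy of $V$ on the right, by joining each hub to its neighbors in earlier layers. The left degrees are at least $KA$, and the right degrees are at most $A$. In $O(\log_Kn)$ rounds, Lemma~\ref{lem:hall} gives an injective map $f$ that sends each hub $u$ to a neighbor $f(u)$ in an earlier layer.

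Now go through the layers from the last to the first, and match each still unmatched hub $u$ of the current layer with $f(u)$. The node $f(u)$ is free at that moment: its own layer has not been processed yet, and no other hub is mapped to it. In the end, all hubs are matched.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\le1/2$ and that $n$ is large. Let $K=\lceil(\log n)^{\eps/10}\rceil$. Apply Lemma~\ref{lem:hubs}, and delete all edges at matched nodes. Then apply Theorem~\ref{thm:tradeoff} with degree bound $3K^2a$. The number of rounds is
\[
O\Big(\frac{\log n}{\log\log n}+(\log n)^{\eps/5}\,(\log a+\log\log n)^2\Big).
\]
If $\log a\le(\log n)^{2/5}$, the second term is $O((\log n)^{9/10})$. Otherwise $(\log n)^{\eps/5}\le(\log a)^{\eps/2}$, and the second term is $O(\log^{2+\eps}a)$. The statement about $\Delta$ follows because the arboricity is at most $\Delta$.
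\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
Since $(2+\eps)(\frac12-\eps)<1$, Theorem~\ref{thm:main} gives $O(\log n/\log\log n)$ rounds. The bound $O(\Delta+\log^*n)$ is from \cite{PR01}. The lower bound combines $\Omega(\min\{\Delta,\log n/\log\log n\})$ from \cite{BBH21} with $\Omega(\log^*n)$ from \cite{Lin92}.
\end{proof}

\section{Extensions and Corollaries}

\subsection{Randomized Maximal Matching}

We use the shattering result of Barenboim, Elkin, Pettie, and Schneider \cite{BEPS16}; see \cite{GHMN26} for a re-examination of such arguments. In $O(\log\Delta)$ randomized rounds, it computes a matching such that, with high probability, the unmatched nodes induce components with at most $n_0=(\Delta\log n)^{O(1)}$ nodes each. We may take $n_0\ge\log n$.

\begin{proof}[Proof of Corollary~\ref{cor:rand}]
Let $T$ be the running time of Theorem~\ref{thm:main} for $n_0$ nodes, degree bound $\Delta$, and identifiers of magnitude $O(n_0^3)$. Then
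\[
T=O\Big(\log^{2+\eps}\Delta+\frac{\log\log n}{\log\log\log n}\Big).
\]
After shattering, apply one step of Linial's color reduction \cite{Lin92} to the $(2T+3)$-th power of each component. This takes $O(T)$ rounds and yields $O(n_0^2\log n)=O(n_0^3)$ colors. Run the algorithm of Theorem~\ref{thm:main} with these colors as identifiers. The colors within distance $T+1$ of any edge are distinct. So the output at its endpoints is the same as for some legal assignment of identifiers, and the result is a maximal matching.

In the stated range of $\Delta$, we have $T=O(\log\log n/\log\log\log n)$, and \cite{PR01} gives the other upper bound. The randomized lower bounds $\Omega(\min\{\Delta,\log\log n/\log\log\log n\})$ and $\Omega(\log^*n)$ are from \cite{BBH21} and \cite{Nao91}.
\end{proof}

\subsection{Approximate Maximum Matching in General Graphs}

Here we apply Lemma~\ref{lem:hereditary} with a much larger $K$. It produces a subgraph of small degree that still has a large matching, and Lemma~\ref{lem:fischer} finishes the job.

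\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $x$ be the given fractional matching, let $\nu=\nu(G)>0$, and set $\delta=1/(4c)$. We may assume that $n$ is large. Let $A$ be the set of nodes with load at least $\delta$. On the edges with no endpoint in $A$, the vector $x/\delta$ is a fractional matching. These edges thus have total value at most $2\delta\nu=\nu/(2c)$. The other edges have total value at most $|A|$. Hence
\begin{equation}\label{eq:heavy}
|A|\ge\frac\nu{2c}.
\end{equation}

\paragraph{Sampling} Let $h=\lceil\delta N^2/2\rceil$. Each $v\in A$ fills an array $y_v$ of length $h$ with neighbors of $v$, using each neighbor $u$ at most $N^2x_{\{u,v\}}$ times. This is possible because $\sum_u\lfloor N^2x_{\{u,v\}}\rfloor\ge\delta N^2-N\ge h$. For a set $T$, let $p_v(T)$ be the fraction of the entries of $y_v$ that lie in $T$. All loads are at most $1$, so
\begin{equation}\label{eq:load}
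\sum_{v\in A}p_v(T)\le\frac{N^2}h\,|T|\le\frac2\delta\,|T|.
\end{equation}

Consider the bipartite graph that has a left copy of $A$, a right copy of $V$, and the adjacencies of $G$ between them. It can be simulated in $G$ with identifiers in $[2N]$. We apply Lemma~\ref{lem:hereditary} to this graph, with degree bound $n$ and $K=2^{\lceil\log^{1/3}n\rceil}$. This takes $O(\log^{2/3}n)$ rounds, and $d=O(K\log n)$. A tape consists of $k=\lceil12d\rceil$ independent uniform indices in $[h]$. The corresponding entries of $y_v$ are the \emph{samples} of $v$. For a left node $v$, the cost of a set $T$ is $k\ln2$ if $p_v(T)\le1/2$ and all samples of $v$ lie in $T$. In all other cases, and for right nodes, the cost is $0$. Condition~\eqref{eq:mgf} holds since $1+2^k\cdot2^{-k}=2$.

Let $H\subseteq G$ be the graph that joins each $v\in A$ to its samples. We claim that every vertex cover $C$ of $H$ has $|C|\ge\delta|A|/8$. Suppose that $|C|<\delta|A|/8$. By~\eqref{eq:load}, fewer than $|A|/2$ nodes of $A$ have $p_v(C)>1/2$. So at least $|A|/4$ nodes $v\in A\setminus C$ have $p_v(C)\le1/2$. Since $C$ is a vertex cover, all their samples lie in $C$. Let $S$ consist of the left copy of $A$ and the right copy of $C$. Then $|S|\le2|A|$, while the total cost of $S$ is at least
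\[
\frac{|A|}4\,k\ln2>2d|A|.
\]
This contradicts Lemma~\ref{lem:hereditary}, and proves the claim.

\paragraph{Capping the Degrees} Call a node \emph{full} if at least $k$ different nodes sampled it. A full node accepts exactly $k$ of the nodes that sampled it, and any other node accepts all of them. Let $H'\subseteq H$ consist of the accepted edges. Its maximum degree is at most $2k$, so $\nu(H')\ge|E(H')|/(4k)$. If $f$ nodes are full, then $|E(H')|\ge kf/2$, and hence $f\le8\nu(H')$.

The full nodes, together with the endpoints of a maximum matching of $H'$, form a vertex cover of $H$. By the claim and~\eqref{eq:heavy},
\[
10\,\nu(H')\ge\frac{\delta|A|}8\ge\frac\nu{64c^2}.
\]
Finally, Lemma~\ref{lem:fischer} finds a matching of size $\Omega(\nu(H'))$ in $O(\log^2k+\log^*n)=O(\log^{2/3}n)$ rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Let $x_e$ be the probability that the randomized algorithm selects $e$, for the given identifiers. This number is determined by the $T(n)$-neighborhood of $e$, so it can be computed deterministically in $O(T(n))$ rounds. The vector $x$ is an $O(1)$-approximate fractional matching. Theorem~\ref{thm:round} turns it into a $c'$-approximate matching, for some constant $c'$.

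As in \cite{Fis17}, we delete all edges at matched nodes and repeat. Each repetition multiplies the maximum matching size of the remaining graph by at most $1-1/c'$. After $O(\log\frac1\eps)$ repetitions, that size is at most $\frac\eps{2+\eps}\,\nu(G)$. The union $M$ of the matchings found then satisfies $\nu(G)\le2|M|+\frac\eps{2+\eps}\,\nu(G)$, that is, $\nu(G)\le(2+\eps)|M|$.

For the last statement, we use the algorithm of Davies-Peck \cite{Dav26}, which finds a constant approximation in $O(\log n/\log^2\log n)$ rounds with probability $1-o(1)$. One extra round, in which adjacent selected edges are dropped, ensures that its output is always a matching.
\end{proof}

\end{document}
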